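\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
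\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\def\tilde{\widetilde}

\begin{document}

\title[The Calder\'on problem for polyharmonic operators]{The anisotropic Calder\'on problem for perturbed biharmonic and polyharmonic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cauchy data of a first order perturbation of the biharmonic operator, measured on any open piece of the boundary, determine a smooth compact Riemannian manifold of dimension $n\ge2$ up to isometry, together with the perturbation. Nothing is assumed about the geometry or the topology. This follows from a uniqueness theorem, up to the natural gauge, for a conformally invariant class of operators of any order $2m\ge4$. The class contains all second order perturbations of the biharmonic operator, as well as the Paneitz and GJMS operators.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

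Throughout, $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary, and $\Delta_g$ is its Laplace--Beltrami operator. Our basic example is the perturbed biharmonic operator
\[
L_{g,X,q}=\Delta_g^2+X+q,
\]
with a complex vector field $X$ and a complex potential $q$. All coefficients are smooth up to the boundary. Since the metric will be unknown, we work in a class of operators that is stable under conformal changes.

\begin{defn}
An operator $P$ of order $2m$, $m\ge2$, is admissible for $g$ if
\[
P=\Delta_g^m+\sum_{j=0}^{m-1}Q_j\Delta_g^j,
\]
where $Q_j$ is a differential operator of order at most $m-j$ with complex coefficients.
\end{defn}

For $m=2$ these are the operators $\Delta_g^2+X'\Delta_g+Q$, where $X'$ is a vector field and $Q$ is an arbitrary operator of order two.

Let $\Gamma\subset\p M$ be open and nonempty. We denote boundary normal coordinates by $(x',x_n)$ and put $\p_\nu=-\p_{x_n}$. The local Cauchy data of $P$ are
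\begin{align*}
\mathcal C^\Gamma_P=\{(u,\p_\nu u,\dots,\p_\nu^{2m-1}u)|_\Gamma:\ &u\in C^\infty(M),\ Pu=0,\\
&\supp(\p_\nu^ju|_{\p M})\subset\Gamma\text{ for }j<m\}.
\end{align*}
For $m=2$ this corresponds to a plate that is clamped outside $\Gamma$. We ask whether $\mathcal C_P^\Gamma$ determines the manifold, the metric and the lower order terms.

Earlier work on perturbed biharmonic operators takes the metric as given. In Euclidean domains, $X$ and $q$ were recovered by Krupchyk, Lassas and Uhlmann \cite{KLU12,KLU14}. See \cite{BG,BK,SS} for perturbations of higher order, and \cite{BKP} for dimension two. On a known manifold, $X$ and $q$ were recovered from full data by Assylbekov and Yang \cite{AY} and by Yan \cite{Yan}. These two papers follow \cite{DKSU,DKLS} in requiring $M$ to be conformal to a subdomain of a cylinder $\R\times M_0$. The first assumes that $M_0$ is simple, and the second that its geodesic $X$-ray transform is injective.

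For second order operators, the recovery of the metric is the anisotropic Calder\'on problem. The real analytic case is treated in \cite{LeU,LaU}, and in \cite{LLS1,CLLT} for the conformal Laplacian and for Schr\"odinger operators. A solution for $\Delta_g$ with smooth $g$ and $n\ge3$ is given in the recent preprint \cite{OA1}, and \cite{OA2} adds a unitary connection of rank two. These theorems do not apply to $L_{g,X,q}$, since harmonic functions cease to be solutions once a perturbation is present.

In the statements below, $\Gamma$ is a nonempty open subset of both $\p M_1$ and $\p M_2$. Near $\Gamma$ we compare the two manifolds by means of their boundary normal coordinates.

\begin{thm}\label{thm_main}
Let $n\ge2$ and $m\ge2$, and let $P_j$ be an admissible operator of order $2m$ on $(M_j,g_j)$, $j=1,2$. Then $\mathcal C^\Gamma_{P_1}=\mathcal C^\Gamma_{P_2}$ if and only if there are a diffeomorphism $\Phi:M_1\to M_2$ and smooth functions $c:M_1\to(0,\infty)$, $b:M_1\to\C\setminus\{0\}$ such that
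\begin{equation}\label{eq_gauge}
\Phi^*g_2=c\,g_1,\qquad \Phi^*P_2=c^{-m}\,b\,P_1\,b^{-1},
\end{equation}
and $\Phi=\Id+O(x_n^{2m})$, $b=1+O(x_n^{2m})$ along $\Gamma$.
\end{thm}

For the operator studied in \cite{Yan}, the functions $b$ and $c$ disappear.

\begin{cor}\label{cor_bi}
If $L_{g_1,X_1,q_1}$ and $L_{g_2,X_2,q_2}$ have the same Cauchy data on $\Gamma$, then there is an isometry $\Phi:(M_1,g_1)\to(M_2,g_2)$ with $\Phi|_\Gamma=\Id$, $\Phi_*X_1=X_2$ and $q_1=q_2\circ\Phi$.
\end{cor}

Recall that the GJMS operator \cite{GJMS} is a natural conformally covariant operator with principal part $\Delta_g^m$, up to sign. It exists if $n\ge3$ is odd or $2m\le n$. For $m=2$ it is the Paneitz operator.

\begin{cor}\label{cor_GJMS}
If the GJMS operators of order $2m\ge4$ of $(M_1,g_1)$ and $(M_2,g_2)$ have the same Cauchy data on $\Gamma$, then there is a conformal diffeomorphism $M_1\to M_2$ which is the identity on $\Gamma$.
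\end{cor}

\begin{rem}
An isometry of $(M,g)$ that fixes $\Gamma$ pointwise is the identity. For smooth coefficients, Corollary \ref{cor_bi} therefore contains the theorem of \cite{Yan}, without the cylindrical structure and without the ray transform. We do not cover the merely continuous coefficients allowed there, and we make no claim about general third order perturbations of $\Delta_g^2$.
\end{rem}

We now explain the proof. Its scheme comes from \cite{OA1}. One enlarges a region where the two operators are already identified. Near a boundary point of this region, solutions of $P_1$ are transferred to solutions of $P_2$ by an operator $T$. The functional $u\mapsto Tu(y)$ is represented by a density on a small sphere about $y$, and the density is estimated by comparing operators that raise and lower the degree of spherical harmonics. A bootstrap then shrinks the spheres to points. We carry this out with geodesic balls of a negatively curved conformal metric, after relating $P_1$ and $P_2$ to second order systems. No statement of \cite{OA1} or \cite{OA2} is assumed.

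In \cite{OA1} the bootstrap closes because $T$ reproduces affine functions. This is not enough for $m\ge2$. Our estimate loses a power of the radius and shows only that $T$ is close to a differential operator of high order. Moreover, $\Delta_gu$ is no longer determined by the first jet of $u$, so that one must exclude transfers such as $u\mapsto u+a\Delta_gu$. We show that the matrix symbol of an approximate intertwining operator satisfies a transport equation on the complex null cone, and this forces the operator to be a change of variables and of gauge. The same equation yields boundary determination.

Section \ref{sec_adm} contains the algebra of admissible operators. The transfer operator is constructed and localized in Section \ref{sec_T}, and estimated in Section \ref{sec_est}. Theorem \ref{thm_main} and its corollaries are proved in Section \ref{sec_proof}, using the boundary determination of Appendix \ref{sec_app}.

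\section{Admissible operators and systems of Laplace type}\label{sec_adm}

Write $\Delta=\Delta_g$, and let $\cD_s$ be the space of operators $\sum_{j\le s}Q_j\Delta^j$ with $Q_j$ of order at most $s-j$. Commutation with $\Delta$ raises the order by at most one. Hence $\cD_s$ is spanned by products of $s$ elements of $\cD_1$, and it depends only on the conformal class of $g$. It follows that admissibility is preserved by transposition, by conjugation with a nonvanishing function, and by multiplication with a positive function, the last of which changes $g$ conformally. Transposes $P^t$ are taken with respect to $dV_g$.

In the rest of this section we work in coordinates. An operator is \emph{reduced} if it has order at most one in $\p_{x_n}$. By division, every operator can be written uniquely as $\sum R_j\Delta^j$ with reduced $R_j$. For admissible $P$ this gives
\begin{equation}\label{eq_normal}
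P=\Delta^m-\sum_{j<m}R_j\Delta^j,\qquad \operatorname{ord}R_j\le m-j.
\end{equation}
If primes refer to a second admissible operator, then
\begin{equation}\label{eq_diff}
P'-P=(\Delta'^m-\Delta^m)-\sum_{j<m}(R_j'-R_j)\Delta'^j-\sum_{j<m}R_j(\Delta'^j-\Delta^j).
\end{equation}
A system is of \emph{Laplace type} if it is the sum of $\Delta\Id$ and a matrix operator of first order.

\begin{lem}\label{lem_sys}
Let $P$ be admissible, and put $Ju=(\p^\alpha\Delta^ju)_{|\alpha|+j\le m-1}$. Let $\iota$ and $\pi$ be the inclusion of, and the projection to, the component $(\alpha,j)=(0,m-1)$.

(i) There is a system $\cL$ of Laplace type with $\cL J=\iota P$.

(ii) There are systems $\cM,\cM'$ of Laplace type and differential operators $E,E'$, of orders bounded in terms of $m$, with the following properties. If $\cM w=0$, then $P\pi w=0$. If $Pu=0$ and $\cM'w'=Eu$, then $w=E'(u,w')$ satisfies $\cM w=0$ and $\pi w=u$.
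\end{lem}

\begin{proof}
If $j<m$ and $\operatorname{ord}Q\le m-j$, then $Q\Delta^ju$ is a first order operator applied to $Ju$. The rows of $\cL$ with $\alpha\ne0$ are thus supplied by the identity $\Delta\p^\alpha\Delta^j=\p^\alpha\Delta^{j+1}+[\Delta,\p^\alpha]\Delta^j$. The row $(0,j)$ with $j<m-1$ is $\Delta w_{0,j}-w_{0,j+1}$, and the row $(0,m-1)$ comes from \eqref{eq_normal}.

For (ii), apply (i) to $P^t$ and let $\cM=\cL^t$. Then $J^t\cM=P\pi$, which is the first assertion. Now let $Pu=0$ and set $w_{0,m-1}=u$. The rows of $\cM w=0$ with $\alpha\ne0$ involve only $u$ and $w'=(w_{\alpha,j})_{\alpha\ne0}$, and they form the system $\cM'w'=Eu$. The rows $(0,j)$, $j=m-1,\dots,1$, successively define $w_{0,j-1}$. The remaining row $(0,0)$ follows from $J^t\cM w=Pu=0$.
\end{proof}

By part (i), the following standard facts for systems of Laplace type hold for admissible operators as well. Norms without a specified space are $L^2$ norms.

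\smallskip
(a) \emph{Carleman estimate} \cite[Chapter 28]{Ho}. Suppose that on a compact set we have $d\psi\ne0$ and
\begin{equation}\label{eq_sub}
\Hess\psi(\xi,\xi)+\Hess\psi(\nabla\psi,\nabla\psi)>0\quad\text{when }\xi\perp\nabla\psi,\ |\xi|=|\nabla\psi|,
\end{equation}
for some metric conformal to $g$. Then $\|e^{k\psi}u\|\le C\|e^{k\psi}Pu\|$ for large $k$ and all $u$ supported in that set. In particular unique continuation holds. With ellipticity, this gives $\|u\|_{H^{2m}}\le C\|Pu\|$ for $u$ supported in a fixed compact set.

(b) \emph{Propagation of smallness.} If $O$ is open and connected, $O'\Subset O$, and $W\subset O$ is a ball, then $\|u\|_{O'}\le C\|u\|_W^\theta\|u\|_O^{1-\theta}$ for solutions in $O$, with some $\theta\in(0,1)$. For concentric balls $W\Subset O'\Subset O$, one can let $\theta\to1$ as $O'$ shrinks to $W$. Both statements follow from (a) with radial weights.

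(c) \emph{Runge approximation} \cite{Ma}. Let $P$ be defined on $\R^n$. A compactly supported distribution $\mu$ that annihilates all solutions on $\R^n$ equals $P^tv$ with $v$ compactly supported, and $v$ vanishes on the unbounded component of $\R^n\setminus\supp\mu$. Hence solutions near a compact set with connected complement are limits there of global solutions.

\smallskip
Apply (c) with $\mu$ supported at a point $x$. Then $v$ is supported at $x$ too, so $\mu$ has order at least $2m$ in $\p_{x_n}$ unless it vanishes. Thus any finite number of the values $\p^\alpha u(x)$, $\alpha_n<2m$, can be prescribed for a global solution $u$. Equivalently, one can prescribe $\p^\alpha\Delta^ju(x)$ for $\alpha_n\le1$, $j<m$.

We turn to the transport equation. For a solution $u$, the vector $Y=(\Delta^ju)_{0\le j<m}$ satisfies $\Delta Y=\sC Y$, where $\sC_{j,j+1}=1$, $\sC_{m-1,i}=R_i$, and the other entries vanish. We say that a matrix operator has \emph{degree} at most $s$ if its $(j,i)$ entry has order at most $s+j-i$. Its \emph{symbol} consists of the terms of exactly these orders, with $\p$ replaced by $\xi$. Under composition, degrees add and symbols multiply. Admissibility says precisely that $\sC$ has degree one. We denote its symbol by $\fc$, and the Hamilton field of $|\xi|_g^2$ by $H$.

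\begin{lem}\label{lem_transport}
Let $P$ be admissible on $\R^n$, let $U$ be a ball, and let $\cI\subset C^\infty(\overline U)$ be an ideal stable under differentiation. Let $\cA$ have degree at most $s$, $s\ge1$, and symbol $\fa$. Let $\dot\sC$ have degree at most one, and let $\dot\Delta$ be a scalar second order operator with principal symbol $h$. Assume that
\begin{equation}\label{eq_lin}
\big((\Delta-\sC)\cA+\dot\Delta-\dot\sC\big)Y\equiv0\mod\cI
\end{equation}
for all global solutions. Then, modulo $\cI$ and multiples of $|\xi|^2_g$,
\begin{equation}\label{eq_transport}
H\fa-[\fc,\fa]\equiv\begin{cases}0,&s\ge2,\\-h\Id,&s=1.\end{cases}
\end{equation}
In particular, for $s=1$ the matrix $\fa-m^{-1}(\operatorname{tr}\fa)\Id$ satisfies the homogeneous equation.
\end{lem}

\begin{proof}
In \eqref{eq_lin} we may replace $(\Delta-\sC)\cA$ by $[\Delta-\sC,\cA]$. The resulting operator has degree at most $s+1$, and its symbol is the difference of the two sides of \eqref{eq_transport}. Divide it by $\Delta$, replace $\Delta Y$ by $\sC Y$, and repeat. Each replacement lowers the degree of the term concerned. We obtain a reduced operator with the same action on $Y$ and the same symbol modulo $|\xi|_g^2$. The reduced jets of $Y$ are arbitrary, so the coefficients of this operator belong to $\cI$.
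\end{proof}

\section{Construction and localization of a transfer operator}\label{sec_T}

This section and the next one prove the following continuation result.

\begin{prop}\label{prop_local}
Let $P_1,P_2$ be admissible of order $2m$ in a neighborhood $B$ of $0\in\R^n$. Let $G_j$ be pseudodifferential operators of order $-2m$ with $P_jG_j=G_jP_j=I$ on $C_0^\infty(B)$. Let $\Omega\subset B$ be an open ball with $0\in\p\Omega$. Assume that $P_1=P_2$ in $\Omega$ and that the kernels of $G_1$ and $G_2$ agree on $\Omega\times\Omega$. Then there are a neighborhood of $0$, and on it a diffeomorphism $\Psi$ fixing $0$ and a nonvanishing function $\beta$, such that $u_2\circ\Psi=\beta u_1$ there whenever $P_ju_j=0$ in $B$ and $u_1=u_2$ in $\Omega$.
\end{prop}

By a conformal change of $g_1$ we can add any multiple of the metric to the second fundamental form of $\p\Omega$ at $0$. We multiply both operators by a suitable positive function, pass to normal coordinates for $g:=g_1$, and shrink $B$ and $\Omega$. We may then assume that $B$ is a ball centered at $0$ and that
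\[
\Omega=\{x\in B:x_n+2|x|^2>0\}.
\]
Put $\rho=x_n+|x|^2$, so that $\rho\le-|x|^2$ on $B\setminus\Omega$. Shrinking $B$ again, we extend $g$ to $\R^n$ so that it is Euclidean outside a small ball and $\Hess_g\rho\ge g$. We extend $P_1$ to an admissible operator on $\R^n$, and denote its space of smooth global solutions by $\cS$.

\begin{prop}\label{prop_T}
There are a ball $U$ about $0$ and a linear map $T$ from $\cS$ to solutions of $P_2$ in $U$ such that $Tu=u$ in $U\cap\Omega$ and $\sup_U|Tu|\le C\|u\|_B$. For every compact $\mathcal K\subset U\setminus(\Omega\cup\{0\})$ there are $d_1,C>0$ such that
\begin{equation}\label{eq_base}
\sup_{\mathcal K}|Tu|\le C\|u\|_{B\cap\{\rho<-d_1\}}.
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1. Extension of solutions.} We use quantitative Runge approximation, in the spirit of \cite{RS}. Let $B_2\Subset B_1\Subset B$ be balls about $0$, and let $u\in L^2(B_1)$ solve $P_1u=0$. Take $\chi\in C_0^\infty(B_1)$ equal to one near $\overline{B_2}$, and a ball $W\Subset\Omega\setminus\overline{B_1}$. For $\phi\in L^2(B_2)$ we have $\langle u,\phi\rangle=\langle[P_1,\chi]u,G_1^t\phi\rangle$. Applying (b) to $G_1^t\phi$ in $B\setminus\overline{B_2}$, we get
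\[
|\langle u,\phi\rangle|\le C\|u\|_{B_1}\big(e^{-k}\|\phi\|+e^{Ck}\|G_1^t\phi\|_W\big),\qquad k=1,2,\dots.
\]
By the Hahn--Banach theorem there are $f_k\in L^2(W)$ with
\[
\|f_k\|\le Ce^{Ck}\|u\|_{B_1},\qquad\|u-G_1f_k\|_{B_2}\le Ce^{-k}\|u\|_{B_1}.
\]
The function $G_2(f_{k+1}-f_k)$ is a solution of $P_2$ in $B_2$. Its norm is $O(e^{Ck})\|u\|_{B_1}$ in $B_2$ and $O(e^{-k})\|u\|_{B_1}$ in $B_2\cap\Omega$. Apply (b) with $\theta$ close to one, starting from a small ball in $\Omega$ that touches $0$. This gives the bound $O(e^{-k/2})\|u\|_{B_1}$ in a fixed neighborhood of $0$. Hence $Tu=\lim G_2f_k$ exists there, and it equals $u$ in $\Omega$. It depends linearly on $u$ by unique continuation.

\textit{Step 2. Proof of \eqref{eq_base}.} For $y\in\mathcal K$ choose uniformly bounded $\mu_y\in L^2(B_1)$ with $Tu(y)=\langle\mu_y,u\rangle$, and let $v_y=G_1^t\mu_y$. If $x\in\Omega\setminus\overline{B_1}$, unique continuation gives
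\[
v_y(x)=T[G_1(\cdot,x)](y)=G_2(y,x).
\]
Next apply Step 1 to the pair $(P_2^t,P_1^t)$, on a ball about $0$ disjoint from $\mathcal K$. It shows that $G_2(y,\cdot)|_\Omega$ extends as a solution of $P_1^t$ to a fixed ball $B_3\subset B_1$ about $0$. Thus $v_y|_{B\setminus\overline{B_1}}$ extends to a solution $v_y'$ of $P_1^t$ in $B\setminus\Sigma$, where $\Sigma=\overline{B_1}\setminus(\Omega\cup B_3)$. The extension is locally bounded, uniformly in $y$.

For some $d_1>0$ we have $\Sigma\subset\{\rho<-d_1\}$. Take $\chi\in C_0^\infty(B\cap\{\rho<-d_1\})$ equal to one near $\Sigma$, and let $\mu_y'=P_1^t((1-\chi)v_y')$. Then $\mu_y-\mu_y'$ is $P_1^t$ applied to a compactly supported function. Hence $Tu(y)=\langle\mu_y',u\rangle$ for $u\in\cS$, which proves \eqref{eq_base}.
\end{proof}

We now fix the gauge. Choose $u^0,\dots,u^n\in\cS$ such that $u^0(0)\ne0$ and the functions $\Re(u^i/u^0)$, $1\le i\le n$, are coordinates at $0$. The functions $\Re(Tu^i/Tu^0)$ agree with them in $\Omega$, so they are coordinates too. We can therefore replace $Tu$ by $\beta^{-1}(Tu)\circ\Psi$, where $\Psi=\Id$ and $\beta=1$ in $\Omega$, so that
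\begin{equation}\label{eq_fix}
Tu^0=u^0,\qquad\Re\big((Tu^i-u^i)/u^0\big)=0,\quad1\le i\le n.
\end{equation}
We transform $P_2$ accordingly, and multiply it by a positive function so that $Q=P_2-P_1$ has no $\p_{x_n}^{2m}$ term. Proposition \ref{prop_T} remains valid on a smaller ball $U$, with all functions smooth on $\overline U$. By unique continuation, Proposition \ref{prop_local} will follow once we show that $Q=0$ near $0$.

Let $p\ge6$ and $K\ge2m$ be large integers, to be chosen in terms of $m$ and $n$ only. Enlarge $\{u^i\}$ to a finite family whose $K$-jets span the $K$-jets of $\cS$ at every point of $\overline U$, and put
\[
e^i=Tu^i-u^i,\qquad h=g_2^{-1}-g^{-1}.
\]
Since $Qu^i=-P_2e^i$, the coefficients of $Q$, and hence those of $h$, are linear combinations of derivatives of the $e^i$ with smooth coefficients.

Fix a smooth convex function $f_0$ on $\R$ that equals $-\log(-t)$ for $t\le-1$ and is affine for $t\ge0$. For small $\delta>0$ and $\tau\ge1/\delta$, let
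\[
F=C_0\rho+10f_0(\tau(\rho+\delta))+10\log\tau,
\]
where $C_0\ge1$ is large compared with the curvature of $g$. Primes will denote derivatives of $F$ in $\rho$. We have
\begin{equation}\label{eq_F1}
F=C_0\rho-10\log(|\rho|-\delta)\quad\text{for }\rho\le-2\delta.
\end{equation}
Moreover $F'\ge C_0$, $F''\ge0$, and, uniformly in $\delta$ and $\tau$,
\begin{equation}\label{eq_F2}
|F^{(j)}|\le C_j(F')^j\ \ (j\ge1),\qquad\frac{10}{\max(-\rho,\delta)}\le F'\le Ce^{F/10}\quad\text{in }U.
\end{equation}

Let $d_0>0$ be small and put $U_0=U\cap\{\rho>-2d_0\}$. The set $U_0\setminus\Omega$ lies within distance $\sqrt{2d_0}$ of $0$. We call the pair $(\delta,\tau)$ \emph{good} if
\[
|e^i|\le e^{-pF}\quad\text{in }U_0\text{ for all }i.
\]
The $e^i$ vanish to infinite order on $\rho=0$. For small $d_0$ we therefore have
\begin{equation}\label{eq_flat}
|e^i|\le\tfrac12e^{-pF}\quad\text{in }U_0\cap\{\rho\le-2\delta\}
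\end{equation}
for all $\delta$ and $\tau$, and every pair $(\delta,1/\delta)$ is good.

Each point $y$ near $0$ is the vertex of a truncated cone of fixed shape on which $\rho\ge\rho(y)$. On these cones we may interpolate with the fixed $C^j$ norms of $e^i$. For good pairs this gives
\begin{equation}\label{eq_small}
|\p^\alpha h|+|\p^\alpha Q|\le C_\alpha e^{-pF/2}\quad\text{in }U_0,
\end{equation}
where $Q$ stands for its coefficients, and $C_\alpha$ is independent of $d_0$, $\delta$ and $\tau$.

Take $d_1<d_0$ as in \eqref{eq_base} for $\mathcal K=U\cap\{-2d_0\le\rho\le-d_0\}\setminus\Omega$, and assume that $\delta\le d_1/2$. Define
\[
r=r_0e^{-F},\qquad\tilde g=r^{-2}g.
\]
By \eqref{eq_F1} we can fix $r_0\ge1$, independent of $\delta$ and $\tau$, so that $B\cap\{\rho<-d_1\}$ has $\tilde g$-diameter less than $1/4$.

The curvature operator of $\tilde g$ is $r^2(R_g-g\wedge S)$, where
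\[
S=\Hess_gF-dF\otimes dF+\tfrac12|dF|^2g.
\]
The eigenvalues of $g\wedge S$ are sums of two eigenvalues of $S$. These sums are at least $2F'$, because $\Hess_gF\ge F'g$. Consequently
\begin{equation}\label{eq_curv}
R_{\tilde g}\le-r^2F'.
\end{equation}
As $F$ is bounded below, $(\R^n,\tilde g)$ is a Cartan--Hadamard manifold. We denote its distance by $\dist$ and its balls by $\tilde B(y,t)$.

\begin{prop}\label{prop_support}
If $d_0$ is small enough and $(\delta,\tau)$ is good, then $|Tu(y)|\le C\|u\|_{\tilde B(y,1/3)}$ for $u\in\cS$, locally uniformly in $y\in U_0$. The constant may depend on $\delta$ and $\tau$.
\end{prop}

\begin{proof}
We say that a compact set \emph{carries} $T$ at $y_0$ if, for each of its neighborhoods $V$, an estimate $|Tu(y)|\le C\|u\|_V$ holds for all $y$ near $y_0$. Let $t_*$ be the least $t\ge1/4$ such that the closure of $\tilde B(y,t)$ carries $T$ at $y$ for every $y\in U_0$. Outside the compact set $U\cap\{\rho\ge-d_0\}\setminus\Omega$ the radius $1/4$ suffices, by the choice of $r_0$. In particular $t_*<\infty$.

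Suppose that $t_*>1/4$, and let $y_0$ be a point of this compact set. We show that a smaller ball carries $T$ at $y_0$. By compactness, this contradicts the definition of $t_*$.

\textit{Step 1. Intersections of carriers.} Suppose that $\Sigma_1$ and $\Sigma_2$ carry $T$ at $y_0$ and are star-shaped in $\tilde g$-normal coordinates at $y_0$. We claim that $\Sigma_1\cap\Sigma_2$ carries $T$ at $y_0$.

Given a neighborhood $V$ of the intersection, take bounded star-shaped neighborhoods $V_j$ of $\Sigma_j$ with $\overline{V_1}\cap\overline{V_2}\subset V$. Represent $u\mapsto Tu(y)$ by $\mu_j\in L^2(V_j)$. By (c) and (a), $\mu_1-\mu_2=P_1^tv$ with $\supp v\subset\overline{V_1}\cup\overline{V_2}$ and $\|v\|_{H^{2m}}\le C$. Let $\chi=1$ near $\overline{V_1}\setminus V$ and $\chi=0$ near $\overline{V_2}\setminus V$. Then $\mu_1-P_1^t(\chi v)$ is a representative supported in $V$, which proves the claim.

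It therefore suffices to find, for each $x_0\in\p\tilde B(y_0,t_*)$, a star-shaped carrier that omits $x_0$.

\textit{Step 2. A pair of Carleman weights.} Take $\tilde g$-normal coordinates $(x^\parallel,x^\perp)$ at $x_0$ and $(y^\parallel,y^\perp)$ at $y_0$, with first axes along the gradients of $\dist(x,y)$. By the second variation formula and \eqref{eq_curv},
\[
\dist(x,y)\ge t_*+x^\parallel+y^\parallel+2a_1|x^\perp|^2+2a_2|y^\perp|^2-O(|x|^3+|y|^3)
\]
with $a_1,a_2>0$. We need a lower bound for $a_2$. By \eqref{eq_F2}, $r$ and $F'$ are comparable to their values at $y_0$ on an initial segment of the connecting geodesic of length $\ell=c\min(1,(rF')^{-1})$. The index form of a normal Jacobi field $V$ is thus at least
\[
\int_0^\ell\big(|V'|^2+cr^2F'|V|^2\big)\,dt\ge c'r^2F'\ell\,|V(0)|^2.
\]
So we may take $a_2=cr\min(1,rF')\ge cre^{-F}$, evaluated at $y_0$, with $c$ independent of $d_0$, $r_0$, $\delta$ and $\tau$. Put
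\[
\psi_1=x^\parallel+a_1\big(|x^\perp|^2-\tfrac12(x^\parallel)^2\big),\qquad\psi_2=y^\parallel+a_2\big(|y^\perp|^2-\tfrac12(y^\parallel)^2\big).
\]
For the metric $\tilde g$, the left side of \eqref{eq_sub} equals $a_j$ at the center. Passing from $\tilde g$ to $r^{-2}g_2$ changes it at $y_0$ by at most
\[
Ca_2|h|+Cr(|\p h|+F'|h|)\le Ce^{-F}a_2,
\]
by \eqref{eq_small}. This is less than $a_2$ if $d_0$ is small. Hence, for some $\varepsilon,c_1>0$, the estimate (a) holds for $(P_1^t,\psi_1)$ in $|x|\le2\varepsilon$ and for $(P_2,\psi_2)$ in $|y|\le2\varepsilon$, and on these sets
\begin{equation}\label{eq_barrier}
\psi_1(x)+\psi_2(y)\le\dist(x,y)-t_*-c_1(|x|^2+|y|^2).
\end{equation}

Let $\eta=c_1\varepsilon^2/2$ and $O=\tilde B(y_0,t_*+\eta)$. On $\overline O$ define $\psi=\max(\psi_1,-\eta)$ where $|x|<2\varepsilon$, and $\psi=-\eta$ elsewhere. By \eqref{eq_barrier}, $\psi=-\eta$ outside $\{|x|<\varepsilon\}$. For large $k$,
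\begin{equation}\label{eq_max}
\|e^{k\psi}v\|\le C\|e^{k\psi}P_1^tv\|,\qquad v\in C_0^\infty(O).
\end{equation}
To see this, cut $v$ off in $\varepsilon<|x|<2\varepsilon$ and apply (a) with $\psi_1$. The commutator and the rest of $v$ are controlled by $e^{-k\eta}\|v\|_{H^{2m}}\le Ce^{-k\eta}\|P_1^tv\|$.

\textit{Step 3. A weighted bound for $T$.} By \eqref{eq_barrier} we can choose a small annulus about $y_0$, a number $t>t_*$, and $c\in(0,\eta)$ with the following properties. First, $\psi(x)+\psi_2(y)\le-4c$ for $y$ in the annulus and $x\in\tilde B(y,t)$. Second, the balls $\tilde B(y,t)$ with $y$ in or inside the annulus stay in a compact subset of $O$. By (c), $Tu(y)$ is then defined at such $y$ for every solution $u\in L^2(O)$. On the annulus,
\[
e^{k\psi_2}|Tu|\le Ce^{-4ck}\|e^{-k\psi}u\|_O.
\]
Interior estimates give the same bound for derivatives of $Tu$ on a smaller annulus, with $3c$ in place of $4c$. Applying (a) for $P_2$ to a cutoff of $Tu$, we obtain
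\begin{equation}\label{eq_gain}
|Tu(y)|\le Ce^{-2ck}\|e^{-k\psi}u\|_O
\end{equation}
in a fixed neighborhood of $y_0$.

\textit{Step 4. Removing $x_0$.} Let $\Sigma=\{x\in\overline O:\psi\le-c/2\}$. It omits $x_0$. For small $\varepsilon$ it is star-shaped, since $\psi_1$ increases along the geodesics from $y_0$. Let $\chi\in C^\infty(\overline O)$ be one near $\{\psi\le-c\}$ and zero near $\{\psi\ge-c/2\}$, and let $V$ be a neighborhood of $\Sigma$.

For $u\in\cS$, the dual of \eqref{eq_max} provides $v_k$ with $P_1v_k=[P_1,\chi]u$ in $O$ and $\|e^{-k\psi}v_k\|_O\le Ce^{ck}\|u\|_V$. The functions $u_k=\chi u-v_k$ are solutions in $O$. By \eqref{eq_gain}, $T(u-u_k)(y)\to0$ and $|T(u_{k+1}-u_k)(y)|\le Ce^{-ck}\|u\|_V$. Summing from a fixed large $k$ gives $|Tu(y)|\le C\|u\|_V$. Thus $\Sigma$ carries $T$ at $y_0$.
\end{proof}

\section{Uniform estimates for the transfer operator}\label{sec_est}

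The numbers $d_0,d_1,r_0$ are now fixed. We shall choose $d_2\ll d_1$ and then $\delta_0\ll d_2$, and we consider only good pairs with $\delta\le\delta_0$. Constants in this section do not depend on $\delta$ or $\tau$. Put
\[
D=U\cap\{\rho\ge-d_2\}\setminus\Omega,\qquad\kappa=(rF')^2,\qquad\sigma=d_2^{-1/2}r.
\]
On $D$ we have $R_{\tilde g}\le-\sigma^2$, $r\le Cd_2^{10}$ and $\kappa\le Cr^{9/5}$, by \eqref{eq_F2} and \eqref{eq_curv}. Hence
\begin{equation}\label{eq_scales}
\kappa=o(r),\qquad r=o(\sigma),\qquad\kappa^{3/2}=o(\sigma^2)\qquad\text{as }d_2\to0.
\end{equation}
On each ball $\tilde B(y,2)$, $y\in D$, the functions $r$ and $F'$ are comparable to their values at $y$, and $|\nabla^jR_{\tilde g}|\le C_j\kappa^{1+j/2}$.

Consider the bundle whose fiber at $y$ consists of the functions on the $\tilde g$-unit sphere in $T_y\R^n$, with the connection $\nabla$ induced by $\tilde g$. We use orthonormal frames, with fiber coordinates $v$, and sum over repeated indices. Let $N$ act on spherical harmonics of degree $l$ as multiplication by $N_l=\max(2l+n-2,\frac12)$. This is an elliptic operator of order one. We give the fibers the inner product $(\varphi,\omega)=\int(N\varphi)\overline\omega$, and integrate over the base with $dV_{\tilde g}$.

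Let $Z_j^*$ be the operator induced by $\p_{v_j}$ on Euclidean harmonic extensions to the unit ball. By the divergence theorem, its adjoint acts on harmonic polynomials of degree $l$ as
\[
Z_j=N_lv_j-|v|^2\p_{v_j}.
\]
We have $Z_jZ_j=0$. Set $X_+=Z_j\nabla_j$ and $\Delta_H=\nabla_j\nabla_j$. The next lemma is a form of the energy identity of Guillemin and Kazhdan \cite{GK}, see also \cite{PSU}.

\begin{lem}\label{lem_energy}
For smooth sections $\omega$ supported in $D$,
\[
\|X_+\omega\|^2-\|X_+^*\omega\|^2\ge c\big(\|N^{1/2}\nabla\omega\|^2+\|\sigma N^{3/2}\omega\|^2\big).
\]
\end{lem}

\begin{proof}
Let $\Theta_{ij}=v_i\p_{v_j}-v_j\p_{v_i}$, and first take $n\ge3$. Direct computation on harmonic polynomials gives
\[
[Z_i^*,Z_j]=N\delta_{ij}-2\Theta_{ij},\qquad Z_iZ_j^*-Z_jZ_i^*=(N-2)\Theta_{ij}.
\]
Also $[\nabla_i,\nabla_j]=-\frac12R_{ijab}\Theta_{ab}$, where $R_{ijji}$ is a sectional curvature of $\tilde g$. Splitting $\nabla_i\nabla_j$ into its symmetric and antisymmetric parts, we find
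\[
[X_+^*,X_+]=-N\Delta_H+\tfrac14NR_{ijab}\Theta_{ij}^*\Theta_{ab}.
\]
In degree $l$ the last term is at least $\sigma^2N_l\,l(l+n-2)$. This proves the lemma in degrees $l\ge1$.

Vertical lines meet $D$ within a segment of length $O(d_2)$. Integrating downward along them gives
\begin{equation}\label{eq_poincare}
\int|z|^2e^{\vartheta F}dx\le Cd_2^2\int|\p_{x_n}z|^2e^{\vartheta F}dx,\qquad\supp z\subset D,\quad\vartheta\ge0.
\end{equation}
With $\vartheta=n-2$, this handles degree zero.

For $n=2$ the only change comes from the value $N_0=\frac12$. In degree one it adds the term $-\|X_+^*\omega\|^2\ge-\|\nabla\omega\|^2$, which is absorbed because $N_1=2$.
\end{proof}

We record a consequence. Let $a(x,\xi)$ be a homogeneous polynomial of degree $l$ in $\xi$, supported over $D$, and denote its $g$-harmonic part by $a^\circ$. For bounded $l$, $\vartheta\in[p,2p]$ and small $d_2$,
\begin{equation}\label{eq_tensor}
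\|e^{\vartheta F}a^\circ\|\le Cd_2^{1/2}\|e^{\vartheta F}(Ha)^\circ\|,
\end{equation}
where the norms now refer to $g$. For $l=0$ this follows from \eqref{eq_poincare}. For $l\ge1$, apply the lemma to $a^\circ$ with the metric $e^{2\gamma F}g$, where $\gamma(2l+n-2)=2\vartheta$. Its proof is unchanged, because $\gamma F'$ is large on $D$. For this metric $X_+a^\circ=\frac12N_le^{-2\gamma F}(Ha)^\circ$, and rewriting the norms in terms of $g$ gives \eqref{eq_tensor}.

\begin{prop}\label{prop_est}
There are $p_0$ and $K_0$, depending only on $m$ and $n$, such that the following holds for $p\ge p_0$, $K\ge K_0$ and small $d_2,\delta_0$. For every good pair there is a function $\zeta$ with $\|\zeta\|_U\le C$ such that
\[
|Tu(y)-u(y)|\le\zeta(y)e^{-(K-K_0)F(y)}\|u\|_{C^K(\overline B)}
\]
whenever $y\in U$ and $u\in\cS$ has vanishing $K$-jet at $y$.
\end{prop}

\begin{proof}
Below, $O(\cdot)$ bounds hold with all derivatives in $v$ and all covariant derivatives in $y$. We write $\Psi^k$ for pseudodifferential operators of order $k$ on the sphere.

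\textit{Step 1. Differentiating traces on moving spheres.} Let $\cM$ be the system that Lemma \ref{lem_sys}(ii) associates to $P_1$. For a solution $w$ put $\tilde w=r^{(n-2)/2}w$ and
\[
\varphi(y)(v)=\tilde w(\exp_yv),\qquad|v|=1.
\]
By the conformal covariance of the Yamabe operator, $\tilde w$ solves a system of Laplace type for $\tilde g$ whose lower order coefficients are $O(r)$. The Jacobi equation gives, for $|v|\le1$,
\[
\exp_y^*\tilde g=dv^2+O(\kappa),\qquad\nabla_j(\tilde w\circ\exp)=(\delta_{jk}+O(\kappa))\,\p_{v_k}(\tilde w\circ\exp).
\]
The covariant derivatives in $y$ of the two $O(\kappa)$ terms are $O(\kappa^{3/2})$.

The system pulled back to the unit ball is close to the Euclidean Laplacian, so its Dirichlet problem is uniquely solvable. The radial derivative of $\tilde w\circ\exp_y$ is given by the Dirichlet-to-Neumann map. By the standard parametrix construction \cite[Chapter 20]{Ho}, \cite{LeU}, this map belongs to $\Psi^1$ and depends smoothly on the coefficients. Each seminorm of its derivatives is controlled by finitely many derivatives of the coefficients. Changing the lower order coefficients changes it only in $\Psi^0$.

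We compare it first with the scalar map of $\exp_y^*\tilde g$, and then with the Euclidean one. This gives $\nabla_j\varphi=(Z_j+S_j+S_j')^*\varphi$, where $S_j$ is scalar and
\[
S_j=O(\kappa),\quad\nabla S_j=O(\kappa^{3/2})\quad\text{in }\Psi^1,\qquad S_j'=O(r)\quad\text{in }\Psi^0.
\]
For every section $\omega$ we thus have
\[
\nabla_j(\varphi,\omega)=(\varphi,\mathsf D_j\omega),\qquad\mathsf D_j=\nabla_j+Z_j+S_j+S_j'.
\]

Let $\cL_2J_2=\iota P_2$ be as in Lemma \ref{lem_sys}(i), and let $\omega$ carry an additional index on which $\cL_2$ acts. Then
\begin{equation}\label{eq_B}
r^{\frac{n+2}2}\cL_2\,r^{-\frac{n-2}2}(\varphi,\omega)=(\varphi,\cB\omega),\quad\cB=(\delta_{ij}+h_{ij})\mathsf D_i\mathsf D_j+O(r)\mathsf D+O(r).
\end{equation}
Here $h_{ij}=O(\kappa^{3/2})$, by \eqref{eq_small}.

\textit{Step 2. An a priori estimate for $\cB$.} For $\omega$ supported in $D$, put
\[
\tn\omega^2=\|N^{-1/2}\nabla^2\omega\|^2+\|N^{1/2}\nabla\omega\|^2+\|\sigma N^{3/2}\omega\|^2.
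\]
We claim that, for small $d_2$,
\begin{equation}\label{eq_apriori}
\tn\omega\le C\|\cB\omega\|.
\end{equation}
The terms of $\cB$ that contain $S'_j$ or an $O(r)$ coefficient contribute at most $C(\|r\nabla\omega\|+\|rN\omega\|)=o(1)\tn\omega$, so we may drop them. Since $Z_jZ_j=0$, what remains is the scalar operator
\[
\cB_1=\Delta_H+2X_++\cB',\qquad\cB'=\sum_{k=0}^2E_k\nabla^k,
\]
with $E_k=O(\kappa)$ and $\nabla E_k=O(\kappa^{3/2})$ in $\Psi^{2-k}$. The coefficient $E_2=h$ is a function of $y$ alone. We claim that
\begin{equation}\label{eq_comm}
[\cB_1^*,\cB_1]=4[X_+^*,X_+]+\sum_{k=0}^3E_k'\nabla^k,
\end{equation}
with $E_k'=O(\kappa)$ in $\Psi^{3-k}$, and with the better bound $E_0'=O(\kappa^{3/2})$ in $\Psi^3$.

The error terms in \eqref{eq_comm} arise in three ways.
\begin{itemize}
\item Two covariant derivatives are interchanged, which produces a curvature operator of size $O(\kappa)$ in $\Psi^1$. In $[\Delta_H,X_+]$ and its adjoint, this operator is either differentiated or followed by $\nabla$. In the commutators with $\cB'$ or $\cB'^*$ it is multiplied by a further $O(\kappa)$.
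\item A derivative falls on some $E_k$. This gives $O(\kappa^{3/2})$.
\item Two scalar coefficients are commuted on the sphere, which lowers the order by one. Here $E_2$ commutes with every coefficient. If both coefficients come from $\cB'$ and $\cB'^*$, the result is $O(\kappa^2)$. Otherwise it is $O(\kappa)$ and retains a factor $\nabla$, since every term of $\Delta_H+2X_+$ contains one.
\end{itemize}
This proves \eqref{eq_comm}.

Integrate by parts once in the term with $k=3$. By \eqref{eq_scales}, the quadratic form of the sum in \eqref{eq_comm} is then $o(1)\tn\omega^2$. Lemma \ref{lem_energy} yields
\[
\|N^{1/2}\nabla\omega\|^2+\|\sigma N^{3/2}\omega\|^2\le C\|\cB_1\omega\|^2+o(1)\tn\omega^2.
\]
Finally, Bochner's formula and $\Delta_H=\cB_1-2X_+-\cB'$ give
\begin{align*}
\|N^{-1/2}\nabla^2\omega\|&\le\|N^{-1/2}\Delta_H\omega\|+o(1)\tn\omega\\
&\le C\|\cB_1\omega\|+C\|N^{1/2}\nabla\omega\|+o(1)\tn\omega.
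\end{align*}
This proves \eqref{eq_apriori}. From now on constants may depend on $d_2$ and $\delta_0$.

\textit{Step 3. The density of $T-I$.} Let $\chi=\chi(\rho)$ be one for $\rho\ge-d_2/2$ and zero for $\rho\le-d_2$. By Proposition \ref{prop_support} and (c), $T$ maps solutions in $\tilde B(y,1/2)$ continuously to smooth functions near $y$. Composing with the Poisson operator of $\tilde B(y,1)$, we get a smooth section $\omega$, supported in $D$, such that
\begin{equation}\label{eq_rep}
(\varphi(y),\omega(y))=r^{\frac{n-2}2}\chi\,J_2(Tu-u)(y),\qquad u=\pi w,
\end{equation}
for all solutions $w$ of $\cM$ that are smooth on the closure of $\tilde B(y,1)$. For global $w$, \eqref{eq_B} gives
\begin{equation}\label{eq_source}
(\varphi,\cB\omega)=r^{\frac{n+2}2}\big([\cL_2,\chi]J_2(Tu-u)-\chi\,\iota Qu\big).
\end{equation}

The first term on the right is supported in $-d_2\le\rho\le-d_2/2$. Near this layer, the metrics $\tilde g$ of all the pairs agree up to a factor $1+O(\delta_0/d_2)$, by \eqref{eq_F1}. Proposition \ref{prop_support} for the single good pair $(\delta_0,1/\delta_0)$ therefore bounds this term by $C\|\varphi(y)\|$. By \eqref{eq_small} and interior estimates, the second term is bounded by $Cr^{n/2}\|\varphi(y)\|$ if $p\ge p_0(m,n)$.

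The traces $\varphi(y)$ of global solutions are dense in the fiber. Indeed, by (c), an annihilating layer distribution equals $\cM^tv$, where $v\in H^1$ vanishes outside the ball, and the solvability of the Dirichlet problem forces $v=0$. Thus \eqref{eq_source} implies $\|\cB\omega\|\le C$. By \eqref{eq_apriori}, $\int\|\omega(y)\|^2dy\le C$.

Now let $y\in D$, and let $u\in\cS$ have vanishing $K$-jet at $y$. Solve $\cM'w'=Eu$ in $\tilde B(y,1)$ with zero boundary values. Lemma \ref{lem_sys}(ii) gives a solution $w$ with $\pi w=u$. Elliptic estimates on the rescaled ball and Taylor's formula show that $\|\varphi(y)\|\le Cr^{K-K_1}\|u\|_{C^K}$, with $K_1$ depending only on $m$ and $n$. The component $(0,0)$ of \eqref{eq_rep} now proves the proposition at the points of $D$ where $\chi=1$. At every other point of $U$, either $Tu=u$ or $F$ is uniformly bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_local}]
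Take $p=\max(p_0,6)$ and $K=K_0+2p+2m$.

\textit{Step 1. Approximation of $T$ by a differential operator.} For $k=1,2$, let $\cI_k$ be the set of $a\in C^\infty(\overline U)$ that vanish in $\Omega$ and satisfy
\[
\sup\big\{\|e^{\vartheta F}a\|_U:(\delta,\tau)\text{ good},\ \delta\le\delta_0\big\}<\infty\quad\text{for all }\vartheta<kp.
\]
By interpolation on cones, the same bounds then hold for every derivative of $a$ in the supremum norm. So the $\cI_k$ are ideals stable under differentiation, and $\cI_1\cI_1\subset\cI_2$. By definition $e^i\in\cI_1$. Our aim is to prove that $e^i\in\cI_2$.

The $K$-jets of $\cS$ form a vector bundle spanned by the $u^i$. Hence there are differential operators $\Lambda_i$ such that $u-\sum_i(\Lambda_iu)(y)u^i$ has vanishing $K$-jet at $y$, for all $u\in\cS$ and $y\in\overline U$. The operator $A=\sum e^i\Lambda_i$ has coefficients in $\cI_1$, and Proposition \ref{prop_est} gives
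\[
Tu\equiv u+Au\mod\cI_2,\qquad u\in\cS.
\]

\textit{Step 2. Reduction of the order.} Let $\Delta,\sC$ belong to $P_1$, and $\Delta',\sC'$ to $P_2$. By \eqref{eq_diff}, the operators $\dot\Delta=\Delta'-\Delta$ and $\dot\sC=\sC'-\sC$ have coefficients in $\cI_1$. Division by $P_1$ gives a reduced matrix $\cA$, with coefficients in $\cI_1$, such that
\[
(\cA Y)_j=\big(\Delta'^j(1+A)-\Delta^j\big)u,\qquad u\in\cS.
\]
The vector $(\Delta'^jTu)_j$ is annihilated by $\Delta'-\sC'$, and it equals $Y+\cA Y$ modulo $\cI_2$. Therefore \eqref{eq_lin} holds with $\cI=\cI_2$.

Suppose that a matrix $\fa$ of homogeneous polynomials vanishes in $\Omega$ and satisfies $H\fa\equiv[\fc,\fa]$ modulo $\cI_2$ and $|\xi|_g^2$. Apply \eqref{eq_tensor} to the entries of $\chi\fa$, with $\chi$ as in \eqref{eq_rep} and $p\le\vartheta<2p$. The term $[\fc,\fa]$ is absorbed, provided that $d_2$ was chosen small in terms of $P_1$, $p$ and $K$. On $\supp d\chi$ the weight is uniformly bounded. We conclude that $\fa^\circ$ has coefficients in $\cI_2$. If $\fa$ is reduced, the same is true of $\fa$.

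By Lemma \ref{lem_transport}, we can therefore lower the degree of $\cA$ modulo $\cI_2$ until it is at most one. At that stage the trace-free part of the symbol also belongs to $\cI_2$. So $\fa\equiv V(\xi)\Id$ for a vector field $V$, and $HV\equiv-h$ modulo $\cI_2$ and $|\xi|_g^2$. In particular $\cA_{01}$, the coefficient of $\Delta u$ in $Au$, belongs to $\cI_2$. The first row of $\cA$ now reads
\[
Tu-u\equiv Vu+au\mod\cI_2,
\]
for some function $a$.

Since $h$ is real, $H(\Im V)\equiv0$, and the argument above gives $\Im V\equiv0$. The first condition in \eqref{eq_fix} says that $Vu^0+au^0\equiv0$. The others then say that $(\Re V)\Re(u^i/u^0)\equiv0$ for $1\le i\le n$. Hence $V\equiv0$ and $a\equiv0$, which proves that $e^i\in\cI_2$.

\textit{Step 3. Letting $\tau\to\infty$.} We now have $|e^i|\le C_1e^{-3pF/2}$ for all good pairs with $\delta\le\delta_0$. By \eqref{eq_F2}, we can fix $\delta$ so small that $C_1e^{-pF/2}\le1/2$ on $\{\rho\ge-2\delta\}$ for every $\tau$. Together with \eqref{eq_flat}, this shows that a good pair $(\delta,\tau)$ satisfies $|e^i|\le\frac12e^{-pF}$ in all of $U_0$.

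The set of good $\tau$ is thus open and closed in $[1/\delta,\infty)$, and it contains $1/\delta$. As $\tau\to\infty$, we have $F\to\infty$ on $\{\rho>-\delta\}$. Hence the $e^i$, and with them $Q$, vanish near $0$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

If $\Phi,b,c$ exist, the relation $u_2\circ\Phi=bu_1$ is a bijection between solutions that preserves the Cauchy data on $\Gamma$. We prove the converse.

\textit{Step 1. Attaching a common cap.} Fix $z\in\Gamma$. By Proposition \ref{prop_bdry}, we may assume that $P_1-P_2$ vanishes to infinite order on $x_n=0$ near $z$. This requires a change of chart and of gauge for $P_2$ which preserves the $(2m-1)$-jets of solutions along $\Gamma$.

Let $\eta\ge0$ be a small bump function on $\Gamma$, supported near $z$ and positive at $z$. Attach the set $\{-\eta(x')\le x_n\le0\}$ to $M_j$. We obtain compact manifolds $\tilde M_j$ with a common connected open subset $W=\{-\eta<x_n<0\}$. Extend both operators by the same admissible operator on the cap.

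The Dirichlet problems on $\tilde M_j$ are Fredholm of index zero. We can make both invertible by adding a common potential supported in $W$. Indeed, if $u$ and $v$ are nonzero elements of a kernel and of the corresponding cokernel, then $uv\not\equiv0$ in $W$, by unique continuation. A small multiple of any $q\in C_0^\infty(W)$ with $\int quv\ne0$ lowers the dimension of this kernel and does not raise that of the other.

Let $G_j$ be the Green operators, and let $f\in C_0^\infty(W)$. By hypothesis there is a solution on $M_2$ with the same Cauchy data as $G_1f|_{M_1}$. Gluing it to $G_1f$ on the cap, we obtain $G_2f$. Thus the kernels of $G_1$ and $G_2$ agree on $W\times W$.

\textit{Step 2. Representing points by solutions.} We use a projective version of the embedding of \cite{LLS2}. Fix a ball $W_0\Subset W$ and boundary defining functions $\varrho_j$ for $\tilde M_j$. For $f\in C_0^\infty(W_0)$, the function $v_j^f=\varrho_j^{-m}G_jf$ is smooth on $\tilde M_j$. We claim that its $1$-jets at any two distinct points can be prescribed.

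A linear relation between these jets defines a functional $\mu$ on $\varrho_j^mC^\infty(\tilde M_j)$ of order at most $m+1\le2m-1$. The distribution $v=\mu\circ G_j$ vanishes in $W_0$ and satisfies $\mu(u)=\langle v,P_ju\rangle$. By unique continuation, $v$ is supported on the boundary and the two points. If $v$ were nonzero, $\langle v,P_ju\rangle$ would involve derivatives of $u$ of order at least $2m$ transversal to this set. Hence $v=0$ and $\mu=0$, which proves the claim.

The same argument shows that, at an interior point outside $\overline{W_0}$, the only relation between the $2m$-jets of the functions $G_jf$ is the equation itself.

Let $Z$ be the set of $x\in\tilde M_1$ for which there are $\Phi(x)\in\tilde M_2$ and $\beta(x)\ne0$ with
\[
v_2^f(\Phi(x))=\beta(x)v_1^f(x)\quad\text{for all }f\in C_0^\infty(W_0).
\]
By the claim and compactness, $Z$ is closed, and $\Phi$ is well defined, injective and continuous. On $W$ it is the identity. The real parts of suitable quotients $v_j^f/v_j^{f'}$ form a chart at any given point of $\tilde M_j$. Therefore $\Phi$, $\Phi^{-1}$ and $\beta$ are locally restrictions of smooth maps.

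\textit{Step 3. Proving that $Z=\tilde M_1$.} Let $\Omega$ be the component of the interior of $Z\setminus\p\tilde M_1$ that contains $W$. By Step 2, $d\Phi$ extends continuously to $\overline\Omega$ and is invertible there. In $\Omega$ we have
\[
(G_2f)\circ\Phi=b\,G_1f,\qquad b=\beta\,(\varrho_2\circ\Phi/\varrho_1)^m.
\]
The statement about $2m$-jets gives
\begin{equation}\label{eq_match}
b^{-1}(\Phi^*P_2)b=c^{-m}P_1,\qquad\Phi^*g_2=cg_1\quad\text{in }\Omega,
\end{equation}
with $c>0$. Put $P_2'=c^mb^{-1}(\Phi^*P_2)b$ and $G_2'=b^{-1}(\Phi^*G_2)bc^{-m}$. The kernel of $G_2'-G_1$ vanishes on $\Omega\times W_0$, and it solves the homogeneous transposed equation in the second variable. So it vanishes on $\Omega\times\Omega$.

Suppose that $\Omega$ is not the whole interior of $\tilde M_1$. Then some interior point $x_0\in\p\Omega$ lies on the boundary of a coordinate ball contained in $\Omega$. Comparing terms of order $2m-1$ in \eqref{eq_match}, we see that $db/b$ is bounded in $\Omega$ near $x_0$. Since $d\Phi(x_0)$ is invertible, the formula for $b$ excludes $\Phi(x_0)\in\p\tilde M_2$.

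Thus $\Phi$ extends near $x_0$ to a diffeomorphism into the interior of $\tilde M_2$, and $b,c$ extend without zeros. Proposition \ref{prop_local}, applied to $P_1$ and $P_2'$, shows that a neighborhood of $x_0$ lies in $Z$. This contradicts $x_0\in\p\Omega$.

\textit{Step 4. Behavior along $\Gamma$.} By Step 3 and symmetry, $\Phi:\tilde M_1\to\tilde M_2$ is a diffeomorphism. Hence $b$ and $c$ are smooth and nonzero up to the boundary. On the cap we have $\Phi=\Id$ and $b=1$, so $\Phi(M_1)=M_2$. Undoing the change made in Step 1, we obtain \eqref{eq_gauge}, with $\Phi=\Id+O(x_n^{2m})$ and $b=1+O(x_n^{2m})$ near $z$.

By unique continuation from $z$, we have $u_2\circ\Phi=bu_1$ for any two solutions with the same Cauchy data on $\Gamma$. By Step 2, this property determines $\Phi$ and $b$. They are therefore independent of $z$, and the asserted expansions hold on all of $\Gamma$. Theorem \ref{thm_main} is proved. \qed

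\begin{proof}[Proof of Corollary \ref{cor_bi}]
Identify the manifolds by $\Phi$, and write $g=g_1$, $g_2=\beta^{-2}g$ and $b_0=\beta^{(n-4)/2}$. For some function $V$ we have $\Delta_{g_2}=\beta^{(n+2)/2}(\Delta_g+V)\beta^{-(n-2)/2}$. Squaring, we find that, modulo operators of first order,
\[
\beta^{-4}b_0^{-1}\Delta_{g_2}^2b_0=\Delta_g^2-4\beta^{-1}\langle\Hess\beta,\nabla^2\rangle+V'\Delta_g
\]
for some function $V'$. Compare this with \eqref{eq_gauge}. The third order terms show that $b/b_0$ is constant. The second order terms then show that $\Hess\beta=\lambda g$ for a function $\lambda$.

Taking the divergence gives $(n-1)d\lambda=-\operatorname{Ric}(\nabla\beta,\cdot)$. So $(d\beta,\lambda)$ satisfies a homogeneous linear system along every curve. It vanishes on $\Gamma$, because $\beta^{-2}=|d\Phi(\p_{x_n})|^2_{g_2}=1+O(x_n^3)$. Hence $\beta=b=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_GJMS}]
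We need only check admissibility, which is evident for the Paneitz operator. In general, the GJMS operator is a linear combination of complete contractions of
\[
\nabla^{a_1}R\otimes\dots\otimes\nabla^{a_k}R\otimes\nabla^lu,\qquad l+\sum_i(a_i+2)=2m.
\]
We show by induction on $l$ that each of them belongs to $\cD_m$. Modulo contractions with smaller $l$, the last factor is the symmetrization of $\nabla^e\Delta^ju$, where $e+2j=l$ and all $e$ indices are contracted with curvature factors. The term vanishes if three of the four indices of some $R$ are contracted with this symmetric tensor. Otherwise $e\le\sum(a_i+2)=2m-l$, that is, $e+j\le m$.
\end{proof}

\appendix
\section{Boundary determination for admissible operators}\label{sec_app}

For $\Delta_g$, the boundary jet of the metric was determined in \cite{LeU}. Here we combine oscillating solutions with Lemma \ref{lem_transport}.

\begin{prop}\label{prop_bdry}
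Assume that $\mathcal C^\Gamma_{P_1}=\mathcal C^\Gamma_{P_2}$. Near each point of $\Gamma$ there are a diffeomorphism $\Phi_0=\Id+O(x_n^{2m})$, a function $b_0=1+O(x_n^{2m})$, and a positive function $a_0$, such that the coefficients of $a_0b_0^{-1}(\Phi_0^*P_2)b_0-P_1$ vanish to infinite order on $x_n=0$.
\end{prop}

\begin{proof}
We change $P_2$ successively by transformations of the stated form, keeping the coefficient of $\p_{x_n}^{2m}$ equal to one. Such changes preserve admissibility and the Cauchy data in the given coordinates.

Assign the \emph{weight} $|\alpha|-j$ to $x_n^j\p^\alpha$. Suppose that $Q=P_2-P_1$ has weight at most $2m-k$, as is always the case for $k=0$. Let $Q_0$ be its part of weight exactly $2m-k$. We shall remove $Q_0$ by a transformation with $\Phi_0=\Id+O(x_n^{k+1})$ and $b_0=1+O(x_n^k)$. Induction on $k$ and Borel's lemma then finish the proof.

\textit{Step 1. An integral identity.} Let $\xi\in\R^{n-1}\setminus\{0\}$, $\lambda_j=|\xi|_{g_j(x',0)}$ and $t=x_n/\varepsilon$. Given a cutoff $\phi(x')$ and $a<m$, we construct
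\[
u_\varepsilon\sim e^{ix'\cdot\xi/\varepsilon-\lambda_1t}\sum_{j\ge0}\varepsilon^jp_j(x',t),\qquad p_0=\phi\,t^a,
\]
supported in the chart and satisfying $P_1u_\varepsilon=O(\varepsilon^\infty)$. The $p_j$ are polynomials in $t$, found by solving equations for the operator $(\p_t^2-\lambda_1^2)^m$. We construct $v_\varepsilon$ for $P_2^t$ in the same way, with $-\xi$ and $\lambda_2$.

By the Fredholm property and unique continuation, $u_\varepsilon$ differs by $O(\varepsilon^\infty)$ from an exact solution whose Dirichlet data are supported in a fixed compact subset of $\Gamma$. For the same reasons, the solution of $P_2$ with the same Cauchy data has $H^{2m}$ norm bounded by a power of $1/\varepsilon$. Apply Green's formula to $v_\varepsilon$ and the difference of these two solutions. This gives $\int(Qu_\varepsilon)v_\varepsilon=O(\varepsilon^\infty)$. The cutoffs are arbitrary, so the leading term yields, for each $x'$,
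\begin{equation}\label{eq_orth}
\int_0^\infty Q_0(x',t,i\xi,\p_t)\big(t^ae^{-\lambda_1t}\big)\,t^{a'}e^{-\lambda_2t}\,dt=0,\qquad a,a'<m.
\end{equation}

For $k=0$ and $a=a'=0$, this says that $(\lambda_1^2-\lambda_2^2)^m=0$. Thus the metrics agree on the boundary and $Q_0=0$. From now on $k\ge1$. We freeze $x'$, make the common metric Euclidean by a linear change of the tangential variables, and write $\Delta$ for the Euclidean Laplacian.

\textit{Step 2. Construction of an intertwining operator.} For $\xi\in\C^{n-1}$, let $L_\xi=(\p_t^2-\xi\cdot\xi)^m$. If $L_\xi u=0$, let $w$ solve $L_\xi w=-Q_0u$ with zero Cauchy data at $t=0$. Then
\[
w(t)=\sum_{l<2m}A_l(t,\xi)\p_t^lu(t),
\]
where $A_l$ is entire, $A_l=O(t^{2m})$, and $A_l(st,\xi)=s^{k+l}A_l(t,s\xi)$.

Let $\xi\ne0$ be real and $u=t^ae^{-|\xi|t}$, $a<m$. Then $w$ is the sum of a polynomial times $e^{-|\xi|t}$ and a growing element of $\ker L_\xi$. The Green form of $L_\xi$ pairs growing and decaying solutions nondegenerately, so \eqref{eq_orth} forces the growing part to vanish. The substitution $(t,\xi)\mapsto(-t,-\xi)$ gives the corresponding statement for $u=t^ae^{|\xi|t}$.

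Now use the basis $(t-t_0)^ae^{\pm|\xi|(t-t_0)}$ of $\ker L_\xi$, whose Cauchy data at $t_0$ do not depend on $t_0$. It follows that $A_l(t_0,\xi)$ is a polynomial in $t_0$, of degree bounded in terms of $k$ and $m$. Being entire and homogeneous, its coefficients are polynomials in $\xi$. We have thus found a differential operator $A$, homogeneous of weight $-k$ and with coefficients $O(x_n^{2m})$, such that
\begin{equation}\label{eq_A}
\Delta^mA+Q_0\ \text{ is divisible on the right by }\Delta^m.
\end{equation}
It has order less than $2m$ in $\p_{x_n}$, and it depends smoothly on the frozen point $x'$.

\textit{Step 3. Proving that $A$ has first order.} We have $g_2-g_1=O(x_n^k)$, and division by a Laplacian respects weights. Taking the terms of top weight in \eqref{eq_diff} therefore gives
\[
Q_0=\dot\Delta_m-\sum_{j<m}\dot R_j\Delta^j,\qquad\dot\Delta_j=\sum_{i<j}\Delta^i\dot\Delta\Delta^{j-1-i}.
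\]
Here $\operatorname{ord}\dot R_j\le m-j$, and $\dot\Delta$ is the part of $\Delta_{g_2}-\Delta_{g_1}$ of weight $2-k$. Define a reduced matrix $\cA$ by
\[
(\cA Y)_j=(\Delta^jA+\dot\Delta_j)u\quad\text{when }\Delta^mu=0.
\]
By \eqref{eq_A}, equation \eqref{eq_lin} holds for $P=\Delta^m$ and $\cI=0$, where $\dot\sC$ has the $\dot R_j$ in its last row and zeros elsewhere.

On the complex null cone, the homogeneous equation \eqref{eq_transport} is now the ordinary differential equation $2\xi_n\p_{x_n}\fa=[\fc,\fa]$. A reduced solution that vanishes at $x_n=0$ therefore vanishes identically. The operators $\dot\Delta_j\in\cD_{j+1}$ contribute to $\cA$ only in degree at most one, and the coefficients of $\Delta^jA$, $j<m$, vanish at $x_n=0$. By Lemma \ref{lem_transport}, $\cA$ has degree at most one. Hence
\[
A=V+a+a'\Delta,
\]
where the vector field $V$ and the functions $a,a'$ are multiples of $x_n^{k+1}$, $x_n^k$ and $x_n^{k+2}$, respectively.

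If $k<2m-2$, then $A=0$, because its coefficients are $O(x_n^{2m})$. If $k\ge2m-2$, then the coefficients of $\dot\Delta_j$, $j<m$, also vanish at $x_n=0$. The case $s=1$ of Lemma \ref{lem_transport} then shows that the symbol of $\cA$ is scalar, so that $a'=0$. It also shows that $V$ is real, since $\dot\Delta$ is real.

\textit{Step 4. Removing $Q_0$.} Let $x'$ vary again, and put $\Phi_0(x)=x+V(x)$ and $b_0=1-a$. The operator $b_0^{-1}\Phi_0^*$ equals $1+A$ up to lower weight. Replace $P_2$ by the normalization of $(b_0^{-1}\Phi_0^*)^{-1}P_2(b_0^{-1}\Phi_0^*)$, which is a transformation of the stated form.

This adds to $Q_0$ the commutator $[\Delta^m,A]$ and a function times $\Delta^m$. By \eqref{eq_A}, the new $Q_0$ is divisible on the right by $\Delta^m$. It has order less than $2m$ in $\p_{x_n}$, so it is zero.
\end{proof}

\end{document}
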